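\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\pn}[1]{\lVert #1\rVert_{*}}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Coulomb electrons are insulating at weak disorder]{One-dimensional Coulomb electrons are insulating in arbitrarily weak random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

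\begin{abstract}
We consider spinless electrons with Coulomb repulsion on a one-dimensional lattice. The external potential is arbitrary and is perturbed by independent noise with unbounded support, for instance Gaussian noise of arbitrarily small variance. We prove that the ground state is insulating at every density and every strength of the repulsion. With probability close to one, a magnetic flux changes the energy on a ring of $L$ sites by at most $C\exp(-L^\beta)$ for any $\beta<1/2$, the one-body density matrix decays at the same stretched exponential rate, and the variance of the charge in an interval is bounded independently of its length. The starting point is a quantitative form of the convexity of the ground-state energy in the number of electrons.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}

The second difference $E_{N+1}+E_{N-1}-2E_N$ of the ground-state energy is the fundamental gap of an $N$-electron system. Its non-negativity is a classical conjecture of density functional theory \cite{PPLB,Lieb}. In three dimensions there are counterexamples with Coulomb forces \cite{DLN24}. In one dimension, Carvalho Corso \cite{Corso} recently proved it for spinless fermions with a convex and non-increasing repulsion, building on the classical case treated in \cite{DLN25}. His theorem needs no small parameter and holds for \emph{every} external potential. Very few facts about interacting electrons are known in such generality.

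For a large system, the question behind the gap is whether the electrons form a metal or an insulator. In a disordered medium the gap is expected to close as the size grows, so its sign cannot decide the matter. Following Kohn \cite{Kohn}, one asks instead whether the energy of a ring of length $L$ feels a magnetic flux. In a metal the effect has order $1/L$, while in an insulator it is exponentially small.

Independent electrons in one dimension are localized by any amount of disorder \cite{KS}. With interactions the answer depends on the force. Giamarchi and Schulz \cite{GS} predicted that localization survives repulsion but is destroyed by sufficiently strong attraction. For the Coulomb repulsion, the clean system is expected to be close to a Wigner crystal \cite{Schulz}, which arbitrarily weak disorder should pin \cite{GRS,FGS,MG,DD}.

The rigorous results on interacting localization concern other regimes. They cover a fixed number of particles \cite{AW,CS}, the Hartree--Fock approximation \cite{Ducatez}, and impenetrable bosons, which reduce to free fermions \cite{SW}. They also cover quasi-periodic chains with small hopping and interaction \cite{Mastropietro}, strongly disordered spin chains under a hypothesis on level spacings \cite{Imbrie}, and low energies in the ferromagnetic XXZ chain \cite{EK}. We know of no previous proof of insulating behaviour for Coulomb electrons at positive density and weak disorder.

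In this paper we give such a proof. We first make the convexity inequality of \cite{Corso} quantitative. Because it is uniform in the potential, it can then take the place of the Wegner estimate in a multiscale argument for the interacting ground state.

\subsection{Main result}

Let $\Z_L=\Z/L\Z$ with $L\ge3$, and let $|x-y|$ be the distance on this ring. On $\wedge^N\ell^2(\Z_L)$ we consider the Hamiltonian with flux $\theta$,
\begin{multline}\label{eq:H}
H_N(\theta)=-\sum_{x=1}^{L-1}\big(a_x^*a_{x+1}+a_{x+1}^*a_x\big)-(-1)^{N-1}\big(\ee^{i\theta}a_L^*a_1+\ee^{-i\theta}a_1^*a_L\big)\\
+\sum_x v_xn_x+\sum_{\{x,y\}}w(|x-y|)\,n_xn_y ,
\end{multline}
where $n_x=a_x^*a_x$ and the last sum runs over pairs of distinct sites. We denote its lowest eigenvalue by $E_N(\theta)$ and write $E_N=E_N(0)$. The sign $(-1)^{N-1}$ only fixes the origin of the flux. It makes the off-diagonal entries of $H_N(0)$ in the occupation basis non-positive, so that $H_N(0)$ has a unique positive normalized ground state $\Psi$. We write $\avg{A}=\avg{\Psi,A\Psi}$, and $N_I=\sum_{x\in I}n_x$ for the charge in an arc $I$. Our assumptions are the following.
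\begin{enumerate}
\item[(W)] The function $w:[1,\infty)\to[0,\infty)$ is convex and non-increasing, and for some $g>0$,
\[ w(m-1)-2w(m)+w(m+1)\ge g\,m^{-3}\qquad\text{for all integers } m\ge2 . \]
\item[(V)] We have $v_x=u_x+\omega_x$, where $u\in\R^L$ is arbitrary and the $\omega_x$ are i.i.d. Their law has unbounded support and a density whose square root belongs to $\mathrm H^1(\R)$.
\end{enumerate}
The main example is $w(r)=g/r$ with Gaussian $\omega_x$ of variance $\sigma^2$, for any $g,\sigma>0$. Condition (W) also holds for $g/r^s$ with $0<s<1$, with another constant, and it is preserved by adding any non-negative, convex and non-increasing repulsion.

\begin{theorem}[The ground state is insulating]\label{thm:main}
Assume \textup{(W)} and \textup{(V)}, and let $0<\beta<1/2$ and $\delta>0$. There is a constant $C$, depending only on $w$, $\beta$, $\delta$ and the law of the noise, with the following property. For all $L$, all $1\le N<L$, every $u$, any two sites $x,y$ and any arc $I$, each of the following bounds holds with probability at least $1-\delta$:
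\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Insensitivity to flux)} $\ \sup_\theta|E_N(\theta)-E_N(0)|\le C\exp(-L^\beta)$;
\item \textup{(Decay of the density matrix)} $\ |\avg{a_x^*a_y}|\le C\exp(-|x-y|^\beta)$;
\item \textup{(Bounded charge fluctuations)} $\ \avg{N_I^2}-\avg{N_I}^2\le C$.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with a metal]
For free electrons at positive density in the potential $v=0$, the three quantities behave like $1/L$, $1/|x-y|$ and $\log|I|$. For the clean Coulomb gas on the line, the flux dependence is still of order $1/L$ and the variance is predicted to grow like $\sqrt{\log|I|}$ \cite{Schulz}.
\end{remark}

\begin{remark}[What is not proved]
The expected decay in (i) and (ii) is exponential. We obtain only a stretched exponential, and only in probability. The proof uses both the Coulomb tail of $w$ and the unboundedness of the noise, so short-range repulsion and bounded noise are not covered. We make no claim about excited states or about electrons with spin.
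\end{remark}

The deterministic input is a strengthened convexity inequality. Its global form reads as follows.

\begin{theorem}[Strong convexity in the particle number]\label{thm:convex}
Assume \textup{(W)}. There is a universal $c>0$ such that, for every $v\in\R^L$ and $1\le k\le\min(N,L-N)$,
\[ E_{N+k}+E_{N-k}-2E_N\ge c\,g\,\frac{k^2(1+\log k)}{L}. \]
\end{theorem}

The logarithm is essential. In Section~\ref{sec:convex} we prove a local version, which shows that the averaged compressibility on length scale $R$ is $O(1/\log R)$. This is a quantum analogue of the Coulomb gap of Efros and Shklovskii \cite{ES}. In Section~\ref{sec:pin} we deduce that a single high barrier blocks the transfer of charge more and more effectively on longer time scales. The mechanism is the orthogonality catastrophe of Anderson \cite{Anderson}, as used by Kane and Fisher \cite{KF} and, for Coulomb forces, in \cite{GRS,FGS}. In Section~\ref{sec:many} we combine many barriers. Rare high barriers were used for the one-particle problem by Simon and Spencer \cite{SS}, and the interpretation of fermionic world lines as a random surface is discussed by Spohn \cite{Spohn}.

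Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $w$ and the law of the noise.

\section{Strong convexity and stability of the charge}\label{sec:convex}

In this section we prove Theorem~\ref{thm:convex} and the probabilistic estimate that follows from its local version.

\subsection{Height functions and the midpoint inequality}

Call $(x,x+1)$ the bond $x$. In the basis of configurations $S\subset\Z_L$ with $|S|=N$,
\[ H\coloneqq H_N(0)=-\sum_x\tau_x+U . \]
Here $U$ is diagonal, and $\tau_x$ is the symmetric matrix with entries $0$ and $1$ that moves a particle across the bond $x$. A \emph{height function} of $S$ is a map $h:\Z\to\Z$ with $h_x-h_{x-1}=n_x$. It satisfies $h_{x+L}=h_x+N$ and is unique up to an additive integer. A hop across the bond $x$ changes $h_x$, and its periodic copies, by $\pm1$. If $h$ and $h'$ describe $N-k$ and $N+k$ particles, then
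\[ h^\uparrow=\Big\lceil\frac{h+h'}2\Big\rceil,\qquad h^\downarrow=\Big\lfloor\frac{h+h'}2\Big\rfloor \]
are height functions with $N$ particles.

We use the following inequality of Klartag and Lehec \cite[Theorem 1.4]{KL}. If $F_1,\dots,F_4:\Z^n\to[0,\infty)$ have finite support and $F_1(z)F_2(z')\le F_3(\lceil\frac{z+z'}2\rceil)F_4(\lfloor\frac{z+z'}2\rfloor)$ for all $z,z'$, then
\begin{equation}\label{eq:KL}
\Big(\sum F_1\Big)\Big(\sum F_2\Big)\le\Big(\sum F_3\Big)\Big(\sum F_4\Big).
\end{equation}
The next lemma is the argument of \cite{Corso}, adapted to the ring.

\begin{lemma}[Midpoint inequality]\label{lem:midpoint}
Let $0\le k\le\min(N,L-N)$. Let $U^-,U^0,U^+$ be real functions on the configurations with $N-k$, $N$ and $N+k$ particles, and let $E^-,E^0,E^+$ be the lowest eigenvalues of the corresponding matrices $-\sum_x\tau_x+U^\bullet$. If $\Delta\in\R$ and
\[ U^-(h)+U^+(h')\ge U^0(h^\uparrow)+U^0(h^\downarrow)+\Delta\qquad\text{for all }h,h', \]
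then $E^-+E^+\ge2E^0+\Delta$.
\end{lemma}

\begin{proof}
Identify a height function with $(h_0,\dots,h_{L-1})\in\Z^L$, and let $\varepsilon=t/n<1$. Consider sequences $h^0,\dots,h^n$ of height functions with $h^0_0=0$ and $|h^{i+1}-h^i|_\infty\le1$. We give such a sequence the weight
\[ \prod_{i=0}^{n-1}\ee^{-\varepsilon U^\bullet(h^i)}\,\varepsilon^{|h^{i+1}-h^i|_1}, \]
and all other sequences the weight zero. With $H^\bullet=-\sum_x\tau_x+U^\bullet$, the total weight is $\avg{1,(1-\varepsilon H^\bullet+O(\varepsilon^2))^n1}$. It converges to $\avg{1,\ee^{-tH^\bullet}1}$ as $n\to\infty$.

Take two sequences, with $N-k$ and $N+k$ particles. Let $b,b'$ be their increments in one coordinate during one step, and let $b^\uparrow,b^\downarrow$ be the increments of the two midpoints. Then $b^\uparrow+b^\downarrow=b+b'$ and $|b^\uparrow-b^\downarrow|\le1$. Hence $|b^\uparrow|,|b^\downarrow|\le1$ and $|b^\uparrow|+|b^\downarrow|\le|b|+|b'|$. The product of the two weights is therefore at most $\ee^{-t\Delta}$ times the product of the weights of the midpoints. From \eqref{eq:KL} we obtain
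\[ \avg{1,\ee^{-tH^-}1}\avg{1,\ee^{-tH^+}1}\le\ee^{-t\Delta}\avg{1,\ee^{-tH^0}1}^2 . \]
The ground states are positive, so the claim follows as $t\to\infty$.
\end{proof}

We now keep track of the energy that is gained by passing to the midpoints. For $\xi=h'-h$ and $M=\lfloor L/2\rfloor$, set
\[ F_m(\xi)=\frac1{m^2}\sum_{x\in\Z_L}\big(|\xi_{x+m}-\xi_x|-1\big)_+^2,\qquad G(\xi)=\frac g4\sum_{m=2}^{M-1}\frac{F_m(\xi)}m . \]

\begin{lemma}[Gain in the interaction]\label{lem:gain}
If $h,h'$ describe $N-k$ and $N+k$ particles, then for every $v$,
\[ U(h)+U(h')-U(h^\uparrow)-U(h^\downarrow)\ge w(M)k^2+G(h'-h). \]
\end{lemma}

\begin{proof}
The one-body terms cancel because $h+h'=h^\uparrow+h^\downarrow$. For $1\le r\le M$ we have
\[ w(r)=w(M)+\sum_{m=2}^Mc_m(m-r)_+ , \]
where $c_m\ge gm^{-3}$ is the second difference of $w$ if $m<M$, and $c_M=w(M-1)-w(M)\ge0$. Two sites at distance $r$ lie together in exactly $(m-r)_+$ arcs of $m\le M$ sites. Hence the interaction energy equals
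\[ w(M)\binom N2+\sum_{m=2}^Mc_m\sum_{x\in\Z_L}\binom{h_{x+m}-h_x}2 . \]
The first term contributes $w(M)k^2$. Let $A,A',A^\uparrow,A^\downarrow$ be the charges of the four configurations in one arc. Then $A^\uparrow+A^\downarrow=A+A'$ and $|A^\uparrow-A^\downarrow|\le1$, with $A^\uparrow=A^\downarrow$ if $A=A'$. Consequently
\[ \binom A2+\binom{A'}2-\binom{A^\uparrow}2-\binom{A^\downarrow}2=\frac{(A-A')^2-(A^\uparrow-A^\downarrow)^2}4\ge\frac{(|A-A'|-1)_+^2}4 . \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
The mean of $\xi_{x+m}-\xi_x$ over $x\in\Z_L$ is $2km/L$. By Jensen's inequality, $F_m(\xi)\ge k^2/L$ for $m\ge L/k$, and so $G(\xi)\ge\frac{gk^2}{4L}(\log k-C)_+$ with a universal $C$. Moreover, (W) gives $w(M)\ge g\sum_{m>M}(m-M)m^{-3}\ge cg/L$. The theorem follows from Lemmas~\ref{lem:midpoint} and~\ref{lem:gain}.
\end{proof}

\subsection{Stability in a random potential}

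For a one-body observable $Y=\sum_x\varphi_xn_x$, let $e(\lambda)$ be the lowest eigenvalue of $H-\lambda Y$. This is a smooth concave function of $\lambda$. We say that $Y$ is \emph{$\gamma$-stable} if
\[ 2e(0)-e(\gamma)-e(-\gamma)\le\gamma/100 . \]
Put $K=H-E_N\ge0$. Since $e(\mp\gamma)\le E_N\pm\gamma\avg Y$, a $\gamma$-stable observable satisfies the operator inequalities
\begin{equation}\label{eq:stable}
\pm\gamma\,(Y-\avg Y)\le K+\gamma/100 .
\end{equation}
Besides the charges $N_I$, we need the observables
\[ Y_{x,R}=\frac1R\sum_{y=1}^R(h_{x+y}-h_x)=\sum_{y=1}^R\Big(1-\frac{y-1}R\Big)n_{x+y}. \]

\begin{proposition}[Averaged compressibility]\label{prop:wegner}
Let $0<\gamma\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every arc $I$, the probability that $N_I$ is not $\gamma$-stable is at most $C|I|\sqrt\gamma$.
\item Let $C\le R\le L/8$ and $\gamma\le R^{-3/5}$. Conditionally on the noise outside $\{x+1,\dots,x+R\}$, the probability that $Y_{x,R}$ is not $\gamma$-stable is at most
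\[ \frac{C\gamma R}{\log R}+CR^{-1/20}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
We average over the potential, in the spirit of \cite{Wegner,AWehr}. Suppose that $\rho\ge\gamma$ and that $\int_{-2\rho}^{2\rho}|e''|\le B$ for every $v$. Then
\[ \frac1{2\rho}\int_{-\rho}^\rho\big(2e(\lambda)-e(\lambda+\gamma)-e(\lambda-\gamma)\big)\dd\lambda\le\frac{\gamma^2B}{2\rho}. \]
Thus $Y$ is $\gamma$-stable in the potential $v-\lambda\varphi$, except for a fraction $50\gamma B/\rho$ of the values $\lambda\in[-\rho,\rho]$. By (V) and the subadditivity of the squared Hellinger distance, the laws of $\omega$ and $\omega-\lambda\varphi$ differ by at most $C|\lambda|\|\varphi\|_2$ in total variation. Therefore, conditionally on the noise outside the support of $\varphi$,
\begin{equation}\label{eq:average}
\Prob(Y\text{ is not $\gamma$-stable})\le50\gamma B/\rho+C\rho\|\varphi\|_2 .
\end{equation}
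For $Y=N_I$ we have $-|I|\le e'\le0$. Taking $B=|I|$ and $\rho=\sqrt\gamma$ proves (i).

For (ii) we need a better value of $B$. Let $h,h'$ both describe $N$ particles, so that $\xi=h'-h$ is periodic and $1$-Lipschitz. Let $\osc_R$ be the largest oscillation of $\xi$ on an interval of length $R$. We claim that
\begin{equation}\label{eq:chain}
\osc_R\le2\osc_m+R/m+\sqrt{RF_m}\qquad\text{for }m\le R\le L/8 .
\end{equation}
Indeed, an interval of length $R$ splits into $m$ arithmetic progressions of step $m$. Along one of them, the sum of $(|\xi_{y+m}-\xi_y|-1)_+^2$ is at most $mF_m$. This progression has at most $R/m$ steps, so by Cauchy--Schwarz $\xi$ varies along it by at most $R/m+\sqrt{RF_m}$. Every point of the interval is within distance $m$ of the progression, which proves \eqref{eq:chain}.

By the definition of $G=G(\xi)$, there is $m\in[R^{0.7},R^{0.8}]$ with $F_m\le CG/\log R$, and there is $m'\in[R^{0.4},2R^{0.4}]$ with $F_{m'}\le CG$. We apply \eqref{eq:chain} to the pairs $(R,m)$ and $(m,m')$ and use $\osc_{m'}\le m'$. This gives
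\[ |Y_{x,R}(h)-Y_{x,R}(h')|\le\osc_R\le CR^{0.4}+C\sqrt{RG/\log R}. \]
Let $\lambda_0=R^{-0.55}$. We use Lemma~\ref{lem:midpoint} with $k=0$, $U^0=U$ and $U^\pm=U\pm\lambda_0Y_{x,R}$. By Lemma~\ref{lem:gain},
\[ 2e(0)-e(\lambda_0)-e(-\lambda_0)\le\sup_{G\ge0}\Big(C\lambda_0R^{0.4}+C\lambda_0\sqrt{RG/\log R}-G\Big)\le\frac{C\lambda_0^2R}{\log R} \]
for every $v$. The left side equals $\int(\lambda_0-|\lambda|)_+|e''(\lambda)|\dd\lambda$. Hence \eqref{eq:average} applies with $\rho=\lambda_0/4$ and $B=C\lambda_0R/\log R$. Since $\|\varphi\|_2\le\sqrt R$, this proves (ii).
\end{proof}

\section{Pinning at a single bond}\label{sec:pin}

We next show that, with high probability, charge crosses a high barrier in the potential only very rarely. The argument takes place in imaginary time.

\subsection{Estimates on path space}

Fix $v$. A \emph{path} on $[0,T]$ is a piecewise constant family $h(t)$ of height functions that changes by single hops, considered up to one additive integer. We give a path with hops at times $t_1<\dots<t_n$ the weight
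\[ \exp\Big(-\int_0^T\big(U(h(t))-E_N\big)\dd t\Big)\dd t_1\cdots\dd t_n . \]
For a non-negative functional $\Phi$, let $[\Phi](S,S')$ be its integral over the paths from $S$ to $S'$. The Dyson series gives $[1]=\ee^{-TK}$. We write $\pn\Phi$ for the operator norm of $[\Phi]$, and we identify events with their indicator functions. Since all entries are non-negative, $\pn\cdot$ is monotone and subadditive. Moreover, if $\Phi_1,\dots,\Phi_n$ depend on the path during non-overlapping time intervals, then
\begin{equation}\label{eq:product}
\pn{\Phi_1\cdots\Phi_n}\le\pn{\Phi_1}\cdots\pn{\Phi_n},
\end{equation}
because $[\Phi_1\cdots\Phi_n]$ is a product of the $[\Phi_i]$ and of contractions $\ee^{-tK}$.

The formula $\bE\,\Phi=\avg{\Psi,[\Phi]\Psi}$ defines a stationary reversible Markov chain with law $\bP$, invariant measure $\Psi^2$ and jump rates $\Psi(S')/\Psi(S)$. We always have $\bE\,\Phi\le\pn\Phi$. We denote the $\mathrm L^p(\bP)$ norm by $\|\cdot\|_p$, and time averages by a bar.

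A function $F$ of the height is \emph{covariant} if $F(h+1)=F(h)+1$. A covariant function is \emph{$\Gamma$-slow} if a hop across the bond $x$ changes it by at most $f_x$, where $\max_xf_x\le\Gamma$ and $\sum_xf_x^2\le\Gamma$.

\begin{lemma}[Three basic estimates]\label{lem:basic}
Let $T\ge1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $F$ be $\Gamma$-slow with $\Gamma\le1$. Let $\alpha$ be piecewise continuous with $|\alpha|\le1$ and with support of measure at most $T$. Then, for $0<a\le1$,
\[ \Big\lVert\,\Big|\int\alpha\dd F\Big|>a\,\Big\rVert_*\le2\exp\Big(-\frac{a^2}{4\Gamma T}\Big),\qquad\Big\|\int\alpha\dd F\Big\|_4\le CT . \]
\item If $Y$ is $\gamma$-stable and $\overline Y$ is its average over an interval of length $T$, then for $a>0$,
\[ \big\lVert\,|\overline Y-\avg Y|>\tfrac1{100}+a\,\big\rVert_*\le2\ee^{-\gamma Ta}. \]
\item If $|v_x-v_{x+1}|\ge\Lambda$, then $\pn{h_x\text{ jumps during }[0,T]}\le CT/\sqrt\Lambda$.
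\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $|s|\le1/\Gamma$. The matrix $[\exp(s\int\alpha\dd F)]$ is a time-ordered exponential. Its generator is obtained from $K$ by multiplying each hopping entry by $\ee^{s\alpha(t)\Delta F}$, where $\Delta F$ is the change of $F$ in that hop. In the symmetric part of the generator this factor becomes $\cosh(s\alpha(t)\Delta F)$. The symmetric part is therefore bounded below by
\[ K-\sum_x\big(\cosh(s\alpha(t)f_x)-1\big)\ge-s^2\alpha(t)^2\Gamma . \]
Hence $\pn{\exp(s\int\alpha\dd F)}\le\ee^{s^2\Gamma T}$. The two claims follow by taking $s=\pm a/(2\Gamma T)$ and $s=\pm1$.

(ii) By \eqref{eq:stable},
\[ \pn{\ee^{\pm\gamma T(\overline Y-\avg Y)}}=\big\|\ee^{-T(K\mp\gamma(Y-\avg Y))}\big\|\le\ee^{\gamma T/100}. \]

(iii) Say $v_x-v_{x+1}\ge\Lambda$, and let $Q=n_x(1-n_{x+1})$. Consider the permutation of configurations that exchanges the two sites. On the range of $Q$ it lowers the one-body energy by at least $\Lambda$. It changes the interaction by at most $2w(1)$, because $w$ is monotone, and it affects only two hopping terms. Since $K\ge0$, it follows that $QKQ\ge(\Lambda-C)Q$. Only three hopping terms fail to commute with $Q$, so $K\ge\Lambda Q-C$ and
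\[ \|Q\ee^{-tK}\|^2\le(C+t^{-1})/\Lambda . \]
The matrix associated with the number of jumps of $h_x$ is $\int_0^T\ee^{-tK}\tau_x\ee^{-(T-t)K}\dd t$. As $\tau_x=Q\tau_x+\tau_xQ$, its norm is at most $2\int_0^T\|Q\ee^{-tK}\|\dd t\le CT/\sqrt\Lambda$.
\end{proof}

We will apply (i) to increments of $F$, to the difference between a value of $F$ and a time average, and to the difference of two time averages. Each of these has the form $\int\alpha\dd F$ with $|\alpha|\le1$.

\subsection{Proof of pinning}

Let $T_j=((j-1)!)^8$, so that $T_{j+1}=j^8T_j$, and let $J$ be the largest $j$ with $T_j\le L/8$. Given $j_0\ge500$, we set
\[ \varepsilon_j=20\sum_{j_0\le i<j}i^{-2}\le\frac1{20}. \]
A \emph{cell} of level $j$ is a time interval of length $T_j$, and a \emph{pair} consists of two adjacent cells. Fix a bond $x$. A pair of level $j$ is \emph{regular} if the averages of $h_x$ over both cells lie within $\varepsilon_j$ of the same integer, which we call its \emph{label}. Two regular pairs that share a cell have the same label. Let
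\[ p_j=\pn{\text{a given pair of level $j$ is irregular}} . \]
We say that the bond $x$ is \emph{pinned} if $p_j\le\exp(-j^{6/5})$ for all $j_0\le j\le J$.

Given $\Lambda$, we call the bond $x$ a \emph{barrier} if $|v_x-u_{x+1}|\ge2\Lambda$. This event depends only on $\omega_x$. Since the noise is unbounded, its probability is at least
\[ \pi_\Lambda\coloneqq\inf_{a\in\R}\Prob(|\omega_0-a|\ge2\Lambda)>0 . \]

\begin{proposition}[Barriers are pinned]\label{prop:pin}
For every $\delta>0$ there are $j_0$ and $\Lambda$, independent of $L$, $N$ and $u$, with the following property. Conditionally on the noise outside the arc $(x,x+L/8]$, if $x$ is a barrier, then it is pinned with probability at least $1-\delta$.
\end{proposition}

\begin{proof}
We may assume $J\ge j_0$. For $j_0\le j<J$, put
\[ R_j=\lceil j^{9/4}T_j\rceil\le L/8,\qquad\gamma_j=j^{-7/4}/T_j . \]
We call $j$ \emph{stable} if $Y_{x,R_j}$ is $\gamma_j$-stable. Since $\gamma_jR_j\le2j^{1/2}$ and $\log R_j\ge j$, Proposition~\ref{prop:wegner}(ii) shows that $j$ is unstable with conditional probability at most $Cj^{-1/2}$.

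\emph{Step 1: the recursion.} Let $b=j^8$. A pair of level $j+1$ consists of $2b$ cells of level $j$. It is regular whenever its $2b-1$ pairs of level $j$ are regular. Thus, for every $j$,
\begin{equation}\label{eq:trivial}
p_{j+1}\le2j^8p_j .
\end{equation}
We claim that, for stable $j$,
\begin{equation}\label{eq:recursion}
p_{j+1}\le Cj^{16}\big(p_j^2+\ee^{-cj^{1/4}}p_j+\ee^{-cj^2}\big).
\end{equation}
Write $\eta=h_x$, $Y=Y_{x,R_j}$ and $X=\eta+Y$. Then $X$ is the mean of $R_j$ heights, so it is $R_j^{-1}$-slow. Let $\overline\eta_i$ be the average of $\eta$ over the cell $i$, and let the pair $i$ consist of the cells $i$ and $i+1$. We consider three kinds of events.
\begin{enumerate}[label=(\alph*)]
\item $|\overline\eta_{i+1}-\overline\eta_i|>5j^4$. In this case, either the averages of $X$ over the two cells differ by more than $1$, or $|\overline Y-\avg Y|>2j^4$ on one of them. By Lemma~\ref{lem:basic}, the event has norm at most $C\ee^{-cj^2}$.
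\item $X$ changes by more than $1/4$ between the two ends of the pair $i$. By Lemma~\ref{lem:basic}(i), this has norm at most $C\ee^{-cj^2}$.
\item For a given interval of $j^2$ cells and one of its endpoints $t$, we have $|X(t)-\overline\eta-\avg Y|>1/5$, where $\overline\eta$ is the average over that interval. Since
\[ X(t)-\overline\eta-\avg Y=(X(t)-\overline X)+(\overline Y-\avg Y), \]
Lemma~\ref{lem:basic} bounds the norm of this event by $C\ee^{-cj^{1/4}}$.
\end{enumerate}
The events (a) and (b), summed over $i$, account for the last term in \eqref{eq:recursion}. By \eqref{eq:product}, the event that two non-overlapping pairs are irregular accounts for the first term. Suppose now that none of these events occurs, and that the pair of level $j+1$ is irregular.

Let $i$ be the first irregular pair of level $j$. All pairs other than $i$ and $i+1$ are regular. So the cells $1,\dots,i$ have a common label $q_-$ if $i\ge2$, and the cells $i+2,\dots,2b$ have a common label $q_+$ if $i\le2b-3$. As (a) does not occur, all $\overline\eta_1,\dots,\overline\eta_{2b}$ are within $11j^4$ of these labels.

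Assume that $i\le j^2$, or $i\ge2b-j^2$, or $q_-=q_+$. Then all but $j^2+1$ of the averages $\overline\eta_1,\dots,\overline\eta_{2b}$ are within $\varepsilon_j$ of one label. The averages over the two cells of level $j+1$ then differ from that label by at most
\[ \varepsilon_j+11j^4(j^2+1)/j^8\le\varepsilon_{j+1}, \]
which contradicts irregularity. Hence $j^2<i<2b-j^2$ and $q_-\ne q_+$.

Consider the $j^2$ cells immediately before the pair $i$, and the $j^2$ cells immediately after it. The averages of $\eta$ over these two intervals differ by at least $9/10$. Since (b) does not occur and $\frac15+\frac14+\frac15<\frac9{10}$, an event (c) occurs on one of the two intervals. These intervals do not overlap the irregular pair $i$. Therefore \eqref{eq:product} and a sum over $i$ give the middle term in \eqref{eq:recursion}.

\emph{Step 2: the initial scale and the stable scales.} By Markov's inequality, the probability that more than $2^n/4$ indices in $[j_0,2^{n+1})$ are unstable is at most $C2^{-n/2}$. We sum over the $n$ with $2^{n+1}>j_0$. With conditional probability at least $1-Cj_0^{-1/2}$, we find that
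\begin{equation}\label{eq:density}
\text{at most $j/4$ indices in $[j_0,j)$ are unstable, for every $j_0\le j\le J$.}
\end{equation}
We fix $j_0$ so that this probability exceeds $1-\delta/2$, and large enough for Step 3. We then fix $\Lambda$ so large that $\Prob(|\omega_{x+1}|>\Lambda)\le\delta/2$ and that the bound in Lemma~\ref{lem:basic}(iii), for $T=2T_{j_0}$, is at most $\exp(-j_0^{3/2})$. If $x$ is a barrier and $|\omega_{x+1}|\le\Lambda$, then $|v_x-v_{x+1}|\ge\Lambda$. A pair during which $h_x$ does not jump is regular, so in this case $p_{j_0}\le\exp(-j_0^{3/2})$.

\emph{Step 3: induction.} Let $\hat p_j=\max\{p_j,\exp(-j^{3/2})\}$. By \eqref{eq:trivial}, we always have $\hat p_{j+1}\le j^9\hat p_j$. If $j$ is stable and $\hat p_j\le\ee^{-j}$, then \eqref{eq:recursion} gives $\hat p_{j+1}\le\ee^{-cj^{1/4}}\hat p_j$. Assume that $\hat p_i\le\exp(-i^{6/5})$ for $j_0\le i<j$. It follows that
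\[ -\log\hat p_j\ge j_0^{3/2}+c\sum_{\substack{j_0\le i<j\\ i\text{ stable}}}i^{1/4}-9j\log j . \]
If $j\le2j_0$, the term $j_0^{3/2}$ makes the right side at least $j^{6/5}$. If $j>2j_0$, then by \eqref{eq:density} at least $j/5$ indices in $[j/2,j)$ are stable. The sum is then at least $cj^{5/4}$, and the same lower bound holds. This closes the induction.
\end{proof}

\section{From a single bond to the insulating state}\label{sec:many}

It remains to prove Theorem~\ref{thm:main}. Part (iii) needs only one pinned bond near each end of the arc. For parts (i) and (ii) we use many of them.

\subsection{Averages over many pinned bonds}

The pinned bonds in an arc are very unlikely to change their labels at the same time, and they are also very unlikely to do so one after another. The next proposition makes this precise.

\begin{proposition}[Frozen averages]\label{prop:frozen}
Let $0<\beta'<1/2$ and $\delta>0$. There is $d_0$ such that the following holds for $d_0\le d\le L/2$ and any $x$. Put
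\[ A_1=[x,x+d),\qquad A_2=[x+d,x+2d),\qquad\nu=\lfloor d^{\beta'}\rfloor . \]
With probability at least $1-\delta$, there are a time $1\le T_*\le d^{11}$ and $1$-slow functions $Z_1,Z_2$, with $Z_i$ depending only on $(h_y)_{y\in A_i}$, such that
\begin{equation}\label{eq:frozen}
\bP\Big(\exists\,q\in\Z:\ |Z_i(t)-q|\le\tfrac1{10}\ \text{ for }i=1,2\text{ and }t=0,T_*\Big)\ge1-3\ee^{-\nu}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\epsilon>0$ with $2\beta'+10\epsilon<1$, and let $r=\lceil d^\epsilon\rceil$. Take $j_0$ and $\Lambda$ from Proposition~\ref{prop:pin}, with $\delta'=\delta/30$ in place of $\delta$. All statements below are for sufficiently large $d$.

\emph{Step 1: the good event for the noise.} In each $A_i$, select $\lfloor d/r\rfloor$ disjoint blocks of $r$ consecutive bonds. We call a block \emph{good} if it contains at least $\sqrt r$ pinned bonds and if $h_y-h_{y'}$ is $r^{-8}$-stable for all $y,y'$ in the block.

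The number of barriers in a block is a sum of independent indicators with mean $\mu\ge\pi_\Lambda r$. It is at least $\mu/2$ with probability tending to one. The expected number of barriers that are not pinned is at most $\delta'\mu$, so their number exceeds $\mu/4$ with probability at most $4\delta'$. By Proposition~\ref{prop:wegner}(i), the stability condition fails with probability at most $Cr^2\cdot r\cdot r^{-4}$. Hence each block is good with probability at least $1-5\delta'$.

By Markov's inequality and another use of Proposition~\ref{prop:wegner}(i), the following two properties hold with probability at least $1-\delta$:
\begin{itemize}
\item each $A_i$ contains at least $d/(4r)$ good blocks;
\item $h_y-h_{y'}$ is $d^{-8}$-stable for all $y,y'\in A_1\cup A_2$.
\end{itemize}
We fix such a realization of the noise.

\emph{Step 2: one variable for each good block.} Let $P_B$ be the set of pinned bonds in a good block $B$, and choose $y_B\in P_B$. For $y\in P_B$, let $k_y$ be an integer nearest to $\avg{h_y-h_{y_B}}$. Define
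\[ X_B=\frac1{|P_B|}\sum_{y\in P_B}(h_y-k_y),\qquad\Theta_B=\varsigma(X_B), \]
where $\varsigma$ is the continuous function that equals $q$ on $[q-\frac14,q+\frac14]$ for each $q\in\Z$ and is affine in between. The function $X_B$ is $r^{-1/2}$-slow.

Let $j$ be the largest index with $T_j\le r^{1/4}$. Then $j_0\le j\le J$ and $8j\log j\ge\frac\epsilon4\log d$, so $p_j\le d^{-100}$ at every pinned bond. Let $T\in[r^9,2r^9]$ be a multiple of $T_j$. We divide time into \emph{windows} of length $T$, and each window into cells of level $j$. A window is \emph{calm} if, for every good block $B$:
\begin{enumerate}[label=(\alph*)]
\item all its pairs are regular at every bond $y\in P_B$;
\item the average of $h_y-h_{y_B}$ over the window is within $1/50$ of $\avg{h_y-h_{y_B}}$, for every $y\in P_B$;
\item at both ends of the window, $X_B$ is within $1/10$ of its average over the adjacent cell of the window.
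\end{enumerate}
By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:calm}
\pn{\text{a given window is not calm}}\le Cd\big(Td^{-100}+\ee^{-cr}+\ee^{-cr^{1/4}}\big)\le d^{-50}.
\end{equation}
In a calm window, (a) assigns a single label $q_y$ to each $y\in P_B$. By (b), the integer $q_y-q_{y_B}$ is within $\frac1{10}+\frac1{50}$ of $\avg{h_y-h_{y_B}}$, so it equals $k_y$. Every cell average of $X_B$ is therefore within $1/20$ of $q_{y_B}$. By (c),
\begin{equation}\label{eq:ends}
\Theta_B=q_{y_B}\qquad\text{at both ends of a calm window.}
\end{equation}

\emph{Step 3: averaging over the blocks.} Fix a good block $B_0$, and let $k_B$ be an integer nearest to $\avg{h_{y_B}-h_{y_{B_0}}}$. Let $Z_i$ be the mean of $\Theta_B-k_B$ over the good blocks in $A_i$. Since $\varsigma$ is $2$-Lipschitz and there are at least $d/(4r)$ such blocks, $Z_i$ is $(16r/d)$-slow.

Let $T_*=d^{10}T$. We group the $d^{10}$ windows in $[0,T_*]$ into $d$ \emph{runs} of $d^9$ consecutive windows, and we exclude three events.
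\begin{enumerate}[label=(E\arabic*)]
\item At least $\nu$ windows are not calm. By \eqref{eq:product} and \eqref{eq:calm}, this has norm at most $(d^{10}d^{-50})^\nu\le\ee^{-\nu}$.
\item For some $i$ and some set of fewer than $\nu$ windows, the increments of $Z_i$ over these windows add up to more than $1/10$ in modulus. By Lemma~\ref{lem:basic}(i), this has norm at most
\[ 4(d^{10}+1)^\nu\exp\Big(-\frac{cd}{r\nu T}\Big)\le\ee^{-\nu}. \]
Here we used $d/(r\nu T)\ge cd^{1-\beta'-10\epsilon}$ and $1-\beta'-10\epsilon>\beta'$.
\item For some run and some good block $B$, the average of $h_{y_B}-h_{y_{B_0}}$ over the run differs from its expectation by more than $1/50$. By Lemma~\ref{lem:basic}(ii), this has norm at most $Cd^2\ee^{-cd}\le\ee^{-\nu}$.
\end{enumerate}
Suppose that none of these occurs. Since $\nu<d$, some run consists entirely of calm windows. By \eqref{eq:ends}, each label $q_{y_B}$ is constant along this run. As (E3) does not occur, $q_{y_B}-q_{y_{B_0}}=k_B$ for all good $B$. Thus $Z_1=Z_2=q\coloneqq q_{y_{B_0}}$ at the start of the run. By \eqref{eq:ends} again, $Z_i$ has zero increment over every calm window. As (E1) and (E2) do not occur, $Z_i$ is within $1/10$ of $q$ at the endpoints of all windows. This proves \eqref{eq:frozen}.
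\end{proof}

\subsection{Proof of the main theorem}

We need one more lemma, which relates the flux to the ground-state Markov chain.

\begin{lemma}[Flux and transported charge]\label{lem:flux}
For every covariant $Z$, every $s>0$ and every $\theta\in\R$,
\[ 0\le E_N(\theta)-E_N(0)\le\frac{\theta^2}{2s}\,\bE\big(Z(s)-Z(0)\big)^2 . \]
\end{lemma}

\begin{proof}
The lower bound follows by replacing a state by its modulus. For covariant $\Theta$, let
\[ \mathcal D(\Theta)=\sum\Psi(S)\Psi(S')(\Delta\Theta)^2, \]
where the sum runs over all hops $S\to S'$. The difference $\Theta-h_0$ is a function of the configuration. Using $\ee^{\pm i\theta(\Theta-h_0)}\Psi$ as a trial state, with the appropriate sign, we get
\[ E_N(\theta)-E_N(0)\le\sum\Psi(S)\Psi(S')\big(1-\cos(\theta\Delta\Theta)\big)\le\tfrac12\theta^2\mathcal D(\Theta). \]
Let $\Theta$ minimize $\mathcal D$. Its Euler--Lagrange equation says that $\Theta(t)-\Theta(0)$ is a martingale, and so $\bE(\Theta(s)-\Theta(0))^2=s\mathcal D(\Theta)$. Write $Z=\Theta+\chi$, with $\chi$ a function of the configuration. The increment $\Theta(s)-\Theta(0)$ is orthogonal to $\chi(0)$ by the martingale property, and to $\chi(s)$ by time reversal. Hence $\bE(Z(s)-Z(0))^2\ge s\mathcal D(\Theta)$.
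\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\beta<\beta'<1/2$. By enlarging $C$, we may assume that $L$ is large, and in (ii) that $|x-y|$ is large.

(i) Apply Proposition~\ref{prop:frozen} with $d=\lfloor L/2\rfloor$, and let $q(t)=\lfloor Z_1(t)+\frac12\rfloor$. By \eqref{eq:frozen}, $q(T_*)=q(0)$ except with $\bP$-probability $3\ee^{-\nu}$. H\"older's inequality and Lemma~\ref{lem:basic}(i) then give
\[ \|q(T_*)-q(0)\|_2\le CT_*\ee^{-\nu/4}. \]
Let $n=\lfloor\ee^{\nu/5}\rfloor$. By stationarity,
\[ \|Z_1(nT_*)-Z_1(0)\|_2\le1+CnT_*\ee^{-\nu/4}\le2 . \]
Lemma~\ref{lem:flux} yields $0\le E_N(\theta)-E_N(0)\le2\pi^2/n\le\exp(-L^\beta)$ for $|\theta|\le\pi$, and $E_N(\theta)$ is $2\pi$-periodic.

(ii) We may assume that $y=x+d$ with $d\le L/2$, and we apply Proposition~\ref{prop:frozen}. The difference $Z_1-Z_2$ is a function of the configuration. Call $S$ \emph{exceptional} if $|Z_1-Z_2|>1/5$ at $S$. By \eqref{eq:frozen}, the exceptional configurations have $\Psi^2$-measure at most $3\ee^{-\nu}$.

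Let $S'$ be obtained from $S$ by moving a particle from $y$ to $x$. This raises the heights on $A_1$ by one and leaves those on $A_2$ unchanged, so it increases $Z_1-Z_2$ by one. Hence $S$ or $S'$ is exceptional. By Cauchy--Schwarz,
\[ |\avg{a_x^*a_y}|\le\sum_S\Psi(S)\Psi(S')\le2(3\ee^{-\nu})^{1/2}\le\exp(-d^\beta). \]

(iii) Take $j_0$ and $\Lambda$ from Proposition~\ref{prop:pin}, with $\delta/8$ in place of $\delta$, and choose $\ell$ with $(1-\pi_\Lambda)^\ell\le\delta/8$. Constants may now depend on $\delta$. Let $s\in[L^4,2L^4]$ be a multiple of $T_J$. We first show that every pinned bond $z$ satisfies
\begin{equation}\label{eq:L2}
\|h_z(0)-\overline{h_z}\|_2\le C ,
\end{equation}
where the average is taken over $[0,s]$.

For $j_0\le j\le J$, let $q_j$ be the average of $h_z$ over $[0,T_j]$, rounded to the nearest integer with ties rounded up. Define $q_{J+1}$ in the same way from $[0,s]$. We have $q_{j+1}=q_j$ unless one of the pairs of level $j$ in the longer interval is irregular. By H\"older's inequality and Lemma~\ref{lem:basic}(i),
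\[ \|h_z(0)-q_{J+1}\|_2\le CT_{j_0}+C\sum_{j_0\le j<J}T_{j+1}(j^8p_j)^{1/4}+Cs(sp_J)^{1/4}. \]
The sum is bounded because $\log T_{j+1}\le8j\log j$ and $p_j\le\exp(-j^{6/5})$. The last term is bounded because $p_J\le L^{-100}$ for large $L$. This proves \eqref{eq:L2}.

Write $N_I=h_b-h_a$. Let $a'$ be the first barrier in $[a,a+\ell]$, and $b'$ the first barrier in $[b,b+\ell]$. The event that a given bond $z$ is the first barrier depends only on the noise outside $(z,z+L/8]$. By Proposition~\ref{prop:pin}, both $a'$ and $b'$ exist and are pinned with probability at least $1-\delta/2$. By Proposition~\ref{prop:wegner}(i), $N_I$ is $L^{-3}$-stable with probability at least $1-CL^{-1/2}\ge1-\delta/2$.

Assume that both events occur. Since $|N_I-(h_{b'}-h_{a'})|\le\ell$ at all times, \eqref{eq:L2} gives $\|N_I(0)-\overline{N_I}\|_2\le C$. Lemma~\ref{lem:basic}(ii) and $0\le N_I\le L$ give
\[ \|\overline{N_I}-\avg{N_I}\|_2\le\tfrac1{50}+2L\ee^{-cL}\le1 . \]
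Hence $\avg{N_I^2}-\avg{N_I}^2=\|N_I(0)-\avg{N_I}\|_2^2\le C$.
\end{proof}

\end{document}
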